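\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[small]{titlesec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{net-theorem}{The $\varepsilon$-Net Theorem}
\newtheorem*{ramsey-theorem}{Ramsey's Theorem for Trees}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sd}{\operatorname{sd}}

\titleformat{\section}{\large\sc}{\thesection.}{1em}{}

\title{\sc Trees in Graph Classes of Unbounded Linear Clique-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every class of graphs of unbounded linear clique-width first-order transduces a subdivision of every binary tree, as conjectured by Gajarsk\'y, Pilipczuk, and Toru\'nczyk. The same argument establishes Seese's conjecture for all classes that exclude a half-graph. The proof uses a decomposition of arbitrary graphs, resembling the staircase decomposition of $321$-avoiding permutations, to replace a dense graph by a sparse skeleton that is definable within it.
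\end{abstract}

\section{Introduction}

In 1983, Robertson and Seymour~\cite{rs1} showed that trees are the only obstructions to bounded path-width, and three years later they showed that walls play the same role for tree-width~\cite{rs5}. These theorems say little about dense graphs, since complete graphs contain every tree and every wall despite having no structure to speak of. For dense graphs the appropriate parameters are linear clique-width and clique-width, which measure how large an alphabet is needed to describe a graph by a word or by a tree.

Obstructions to these parameters are much harder to identify. Induced subgraphs suffice in special settings, as in Lozin's work on bipartite permutation graphs~\cite{lozin} and in that of Brignall, Opler, and Vatter on the modular decomposition~\cite{bov}. In general, one asks instead that the obstruction be \emph{definable}. This viewpoint goes back to Seese~\cite{seese}, whose conjecture, in its modern form, states that a class of graphs with a decidable monadic second-order theory has bounded clique-width. Courcelle and Oum~\cite{co} proved this for the stronger logic which can also count modulo $2$, and Dawar and Sankaran~\cite{ds} verified it for many particular classes. In the linear case, Blumensath and Courcelle~\cite{bc} raised the question of whether trees can always be defined in a class of unbounded linear clique-width. Boja\'nczyk and Ohlmann~\cite{bo} proved that they can, using monadic second-order logic with modular counting.

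Gajarsk\'y, Pilipczuk, and Toru\'nczyk~\cite{gpt} conjectured that neither counting nor quantification over sets is needed. According to their conjectures, first-order logic defines subdivided binary trees in every class of unbounded linear clique-width, and subdivided walls in every class of unbounded clique-width. The analogous statement for shrub-depth and paths was established by Ossona de Mendez, Pilipczuk, and Siebertz~\cite{ops}. We prove the first conjecture in full, and the second for a broad family of classes.

We now give the definitions required to state these results. All graphs are finite. A \emph{transduction} takes a fixed number of copies of its input (remembering which elements are copies of one another), \emph{marks} a fixed number of arbitrary subsets, defines a new relation by a fixed first-order formula, and restricts this relation to a marked subset. The class $\C$ \emph{transduces} the class $\D$ if a single transduction can produce every member of $\D$ from some member of $\C$. This relation between classes is transitive. Allowing the formula to quantify over sets of vertices gives \emph{monadic second-order transductions}.

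A graph is \emph{subcubic} if its maximum degree is at most three, and a \emph{binary tree} is a subcubic tree. We write $T_h$ for the set of words of length at most $h$ over $\{0,1\}$, and call $T_h$ with its prefix order a \emph{tree order}. Tree orders transduce all binary trees, by way of their cover relations. Finally, a class \emph{excludes a half-graph} if for some $n$ none of its members has distinct vertices $a_1,\dots,a_n,b_1,\dots,b_n$ such that $a_i$ is adjacent to $b_j$ precisely when $i\le j$.

\begin{theorem}
\label{thm-linear}
A class of graphs has unbounded linear clique-width if and only if it transduces a class containing a subdivision of every binary tree.
\end{theorem}

\begin{theorem}
\label{thm-walls}
Let $\C$ be a class of graphs of unbounded clique-width. If $\C$ excludes a half-graph, or does not transduce all tree orders, then it transduces a class containing a subdivision of every wall.
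\end{theorem}

Our approach resembles, and borrows terminology from, the work of Albert, Brignall, Ru\v{s}kuc, and Vatter~\cite{abrv} on $321$-avoiding permutations, which was itself inspired by~\cite{lozin}. They arrange a permutation in a staircase of cells. The relation between two distant cells is dictated by their indices, so all the information lies in the \emph{dominoes} formed by consecutive cells, and each domino can be read as a word. When a certain universal configuration is excluded, this system of interlocking words can be cut into \emph{panels} which communicate through boundedly many letters. Listing the panels gives a single word over a finite alphabet.

In Section~\ref{sec-staircases} we construct staircases in arbitrary bipartite graphs. Their dominoes need not be simple, so the construction must be iterated, and Sections~\ref{sec-copies}--\ref{sec-detecting} show that boundedly many iterations suffice unless one of our obstructions appears. In Section~\ref{sec-ladders} we prove that the resulting system of interlocking words can be chosen to be first-order definable. That system is a sparse graph, and in Section~\ref{sec-skeletons} the theorem of Robertson and Seymour cuts it into panels.

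For background on the width parameters and on transductions we refer to Courcelle and Engelfriet~\cite{ce}. We use the parameters only through the following facts.
\begin{enumerate}[label=\textup{(W\arabic*)}, leftmargin=*]
\item The subgraphs of the members of a class of unbounded path-width (resp., tree-width) include a subdivision of every binary tree (resp., wall)~\cite{rs1,rs5}.
\item Bounded path-width (resp., tree-width) implies bounded linear clique-width (resp., clique-width), and the latter two properties are preserved by monadic second-order transductions~\cite{ce}.
\item Binary trees have unbounded linear clique-width~\cite{gw}.
\end{enumerate}

\section{Sums and Staircases}
\label{sec-staircases}

Until Section~\ref{sec-skeletons} we work with bipartite graphs whose two sides have been designated as \emph{rows} and \emph{columns}. Isomorphisms must respect this designation. We call induced subgraphs \emph{boxes} and identify them with their vertex sets. A graph is \emph{$F$-free} if none of its boxes is a copy of $F$, and a class is \emph{hereditary} if it is closed under taking boxes. Two boxes are \emph{separated} if they are disjoint and no edge joins them.

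The \emph{complement} of $X$ is formed by exchanging the edges and non-edges between rows and columns. The \emph{orientation} of $X$ has one arc for every row $a$ and column $b$, namely $a\to b$ if they are adjacent and $b\to a$ if they are not. Given a partition of $X$ into boxes $X_1,\dots,X_m$, called \emph{terms}, we say that $X$ is
\begin{itemize}
\item the \emph{disjoint sum} $X_1\sqcup\cdots\sqcup X_m$ if the terms are pairwise separated,
\item the \emph{complete sum} $X_1\boxtimes\cdots\boxtimes X_m$ if they are pairwise separated in the complement, and
\item the \emph{ordered sum} $X_1\oslash\cdots\oslash X_m$ if every arc between two terms leads from the earlier to the later.
\end{itemize}
These are the operations in the canonical decomposition of Fouquet, Giakoumakis, and Vanherpe~\cite{fgv}. Each comes with a notion of distance: the $\sqcup$-distance is measured in $X$, the $\boxtimes$-distance in its complement, and the $\oslash$-distance along directed paths of its orientation. For $\circ\in\{\sqcup,\boxtimes,\oslash\}$, a box $Y$ is \emph{$(\circ,r)$-tight in $X$} if the $\circ$-distance in $X$ from any vertex of $Y$ to any other is at most $r$. The paths involved may leave $Y$.

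The \emph{staircase depth} $\sd(X)$ is defined recursively. Graphs with at most one vertex have depth $0$. A graph has depth at most $d+1$ if its rows can be split into two sets and its columns into two sets (possibly empty) so that each of the four resulting boxes is a sum, of any kind and with any number of terms, of graphs of depth at most $d$. Similar decompositions, without ordered sums, were used by Harms, Wild, and Zamaraev~\cite{hwz}. The following properties are immediate by induction.

\begin{observation}
\label{obs-depth}
Depth is unchanged by complementation and does not increase on passing to a box. Complete and edgeless bipartite graphs have depth at most $1$. If the rows and the columns of $X$ are each partitioned into at most $2^k$ parts, then some row part and column part form a box of depth at least $\sd(X)-k$.
\end{observation}

Our staircases consist of the layers of a breadth-first search. They allow us to pass to a tight box at a bounded cost in depth.

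\begin{proposition}
\label{prop-ordered-staircase}
Every bipartite graph $X$ has a $(\oslash,7)$-tight box of depth at least $\sd(X)-2$.
\end{proposition}
\begin{proof}
The graph $X$ is an ordered sum of the strong components of its orientation, so one of these, $Z$, has depth at least $\sd(X)-1$. We may assume that $Z$ has more than one vertex, and we work within $Z$.

Choose a row $z$ whose set of in-neighbours is maximal under inclusion. Every row either reaches $z$ in two steps or has the same in-neighbours as $z$. As every vertex has an out-neighbour, it follows that every column reaches $z$ in at most three steps, and every row in at most four.

Let the cell $C_i$ consist of the vertices at directed distance $i$ from $z$, and for $i\ge -1$ define the domino $D_i=C_i\cup C_{i+1}$. The cells consist alternately of rows and of columns, and if $j\ge i+3$ then all arcs between $C_i$ and $C_j$ lead from $C_j$ to $C_i$. Split the rows and the columns according to the indices of their cells modulo $4$. Each of the four resulting boxes is the ordered sum, in decreasing order of index, of the dominoes in one residue class modulo $4$. Thus some domino has depth at least $\sd(Z)-1$.

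It remains to check tightness, so let $u$ and $v$ lie in a common domino, with $u\in C_j$. If $j\ge 3$ then $u$ has an arc to every vertex of $C_{j-3}$, and one of these reaches $v$ in at most four steps. If $j\le 2$ then $u$ reaches $v$ by way of $z$ in at most $4+3$ steps.
\end{proof}

For the other two sums a single staircase is not enough. The repeated layering in the next proof is adapted from the decomposition of minor-free graphs due to Klein, Plotkin, and Rao~\cite{kpr}.

\begin{proposition}
\label{prop-tight}
Let $\C$ be a class of bipartite graphs which transduces no class containing a subdivision of every subcubic graph. Then there is an integer $r$ such that, for each $\circ\in\{\sqcup,\boxtimes,\oslash\}$, every $X\in\C$ has a $(\circ,r)$-tight box of depth at least $\sd(X)-r$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop-ordered-staircase} and complementation, it suffices to treat $\sqcup$. Consider the transduction which marks some vertices as \emph{ports}, adds an edge between any two ports at distance at most $6$, and takes an induced subgraph. By hypothesis there is a subcubic graph $H$, say on the vertices $0,1,\dots,t-1$, no subdivision of which can be produced from $\C$ in this way.

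Let $X_0$ be a component of $X$ of maximum depth. Given the connected box $X_i$, arrange its vertices in cells according to their distance in $X_i$ from some root, and split by residues modulo $4$ as before. Each of the four boxes is now a disjoint sum of components of dominoes. Hence some component $X_{i+1}$ of a domino has depth at least $\sd(X_i)-1$. This gives $\sd(X_t)\ge\sd(X)-t-1$, and we claim that $X_t$ is $(\sqcup,26t)$-tight in $X$.

Suppose not. For $0\le i<t$, let $X_{i+1}$ lie in the cells of $X_i$ with indices $c_i$ and $c_i+1$. We have $c_i\ge 2$, as otherwise $X_t$ would be $(\sqcup,4)$-tight. The union $R_i$ of the cells of $X_i$ with indices at most $c_i-2$ is connected and is separated from $X_{i+1}$. Therefore $R_0,\dots,R_{t-1}$ are pairwise separated. Moreover, every vertex of $X_t$ is within distance $3$ of each of them.

Because $X_t$ is connected, it contains vertices whose distances in $X$ from a suitable starting vertex are $0,13,26,\dots,26t$. Assign distinct vertices $v_e$ from this list to the edges $e$ of $H$. For each edge $e=ij$, choose a port in $R_i$ and a port in $R_j$, both within distance $3$ of $v_e$. Two ports are then within distance $6$ if and only if they were chosen for the same edge.

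Let $S_i$ be a minimal nonempty connected box of $R_i$ containing its ports, of which there are at most three. This box is a tree. Indeed, a $2$-connected block of the bipartite graph $S_i$ would have at least four vertices, and by minimality each of these would either be a port or cut off a port from the rest of the block. Unless $S_i$ is a single vertex, its leaves are all ports. The trees $S_i$ and the added edges therefore form a subdivision of $H$, a contradiction.
\end{proof}

\section{Separating Copies of a Pattern}
\label{sec-copies}

Our other means of simplifying a graph is to partition it into boundedly many boxes. In this section we show that such a partition disposes of the copies of a pattern $F$ unless two of them form a sum. The argument follows the proof by Alon, Brightwell, Kierstead, Kostochka, and Winkler~\cite{abkkw} that majority tournaments have small dominating sets, and it relies on the following result of Haussler and Welzl~\cite{hw}.

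\begin{net-theorem}
Given a family of VC-dimension at most $d$ on a finite probability space and $\varepsilon>0$, there is a set, of size bounded in terms of $d$ and $\varepsilon$, which meets every member of the family of probability at least $\varepsilon$.
\end{net-theorem}

\begin{proposition}
\label{prop-copies}
Let $\C$ be a hereditary class which omits some bipartite graph, and let $F$ be a bipartite graph with at least one edge. There is an integer $k$ with the following property. If $X\in\C$ contains none of $F\sqcup F$, $F\boxtimes F$, and $F\oslash F$, then its rows and its columns can each be partitioned into at most $k$ parts so that every resulting box is $F$-free or complete.
\end{proposition}
\begin{proof}
We may assume that $X$ contains $F$. Say that a vertex \emph{splits} a copy $K$ of $F$ if it belongs to $K$, or if it has both a neighbour and a non-neighbour among the vertices of $K$ on the opposite side. One copy splits another if one of its vertices does.

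Of any two copies $K$ and $K'$, equal or not, at least one splits the other. Otherwise they would be disjoint, and the adjacency matrix between the rows of either and the columns of the other would have constant rows and constant columns. Both matrices would then be constant, making $K\cup K'$ one of the three excluded sums.

Consequently, if $K$ and $K'$ are drawn independently from any one distribution on copies, then $K$ splits $K'$ with probability at least $1/2$. By the minimax theorem, there is a distribution for $K$ under which this holds for every fixed $K'$. Choosing a uniformly random vertex of $K$, we obtain a distribution on the vertices of $X$ under which the set of vertices splitting any given copy has probability at least $1/(2|F|)$.

Since $\C$ is hereditary and omits a bipartite graph, the neighbourhoods in its members have bounded VC-dimension. The set of vertices splitting a copy is a Boolean combination of boundedly many neighbourhoods and singletons, so these sets also have bounded VC-dimension. The $\varepsilon$-Net Theorem now provides a set $S$ of bounded size such that every copy is split by a vertex of $S$.

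Put each vertex of $S$ in a part of its own, and partition the remaining rows and columns according to their neighbours in $S$. Suppose that a resulting box contains a copy $K$, and let $v\in S$ split $K$. As $v$ cannot distinguish two vertices in the same part, it belongs to $K$. Thus one side of the box is $\{v\}$, and since $F$ has an edge, the box is complete.
\end{proof}

\section{Nests}
\label{sec-nests}

If depth is unbounded, then neither of our two simplifications can succeed. The failure of one gives two copies of a pattern forming a sum, the failure of the other places this sum tightly inside a larger pattern, and we can alternate between these steps indefinitely. We now describe the configuration that results.

We refer to the members of $T_h$ as \emph{nodes}. Those of length $h$ are \emph{leaves} and the others are \emph{internal}. The node $y$ is \emph{below} $x$ if $x$ is a prefix of $y$ (we allow $y=x$), the \emph{meet} $x\wedge y$ is the longest common prefix of $x$ and $y$, and incomparable nodes are ordered from left to right lexicographically. A \emph{$(\circ,r)$-nest of height $h$} in a bipartite graph is a family of boxes $V_x$, for $x\in T_h$, satisfying three conditions.
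\begin{enumerate}[label=\textup{(N\arabic*)}, leftmargin=*]
\item For every leaf $\ell$, the box $V_\ell$ is a single edge.
\item For every internal node $x$, the boxes $V_{x0}$ and $V_{x1}$ lie in $V_x$ and form the sum $V_{x0}\circ V_{x1}$.
\item For every internal node $x$, the box $V_{x0}\cup V_{x1}$ is $(\circ,r)$-tight in $V_x$.
\end{enumerate}

\begin{proposition}
\label{prop-nests}
Let $\C$ be a hereditary class of bipartite graphs of unbounded depth which transduces no class containing a subdivision of every subcubic graph. Then for some $\circ$ and $r$, the members of $\C$ contain $(\circ,r)$-nests of every height.
\end{proposition}
\begin{proof}
Take $r$ from Proposition~\ref{prop-tight}, and note that $\C$ must omit some bipartite graph. Call a nonempty bipartite graph $F$ \emph{removable} if there is an integer $k$ such that every $X\in\C$ has an $F$-free box of depth at least $\sd(X)-k$, and \emph{persistent} otherwise. Persistent graphs belong to $\C$, and a single edge is persistent because depth is unbounded. Since $\C$ is hereditary, finitely many removable graphs can be removed one after another, at a bounded total cost in depth.

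Let $F$ be persistent and have an edge. First, at least one of the three sums $F\circ F$ is persistent. Otherwise we could remove all three and apply Proposition~\ref{prop-copies} and Observation~\ref{obs-depth} to reach, at bounded cost, a box which is $F$-free or complete. A complete box can be replaced by the empty box at a further cost of $1$, so $F$ would be removable.

Second, for each $\circ$ there is a persistent graph containing a $(\circ,r)$-tight copy of $F$. Otherwise we could remove the finitely many graphs on at most $|F|+r|F|^2$ vertices that contain such a copy. In the box that remains, every $(\circ,r)$-tight box is $F$-free, so $F$ would be removable by Proposition~\ref{prop-tight}. Applying this three times, we obtain a persistent graph $F^+$ containing a copy of $F$ which is tight in all three senses.

We may therefore define persistent graphs $F_0,F_1,\dots$ by letting $F_0$ be an edge and setting
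\[
	F_{n+1}=F_n^+\circ_n F_n^+
\]
for a suitable sum $\circ_n$. Some sum $\circ$ is used infinitely often, and $F_0$ is a $(\circ,r)$-nest of height $0$. If one of the graphs $F_n$ contains a $(\circ,r)$-nest of height $h$ then so do all later ones, so we may assume that $\circ_n=\circ$. The two copies of this nest in $F_{n+1}$, together with the box $F_{n+1}^+$ at the root, form a nest of height $h+1$ in $F_{n+2}$.
\end{proof}

\section{Detecting Tree Orders}
\label{sec-detecting}

A nest is indexed by a tree, but this tree need not be visible to a formula, because we know nothing about most of the edges between $V_x$ and the boxes inside it. We gain control of those edges by passing to a subtree.

By a \emph{subtree} of $T_n$ of height $h$ we mean the image of an injection $T_h\to T_n$ which preserves leaves, meets, and the left-to-right order; we identify it with $T_h$. The restriction of a nest to a subtree is again a nest. Two tuples of nodes have the same \emph{shape} if the correspondence between them extends to a bijection between their closures under meets which preserves meets, leaves, internal nodes, and the relations ``$y$ is below $x0$'' and ``$y$ is below $x1$''.

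\begin{ramsey-theorem}
For all $h$, $k$, and $c$ there is an integer $n$ such that, for every $c$-colouring of the $k$-tuples of nodes of $T_n$, there is a subtree of height $h$ in which the colour of a tuple depends only on its shape.
\end{ramsey-theorem}

For tuples of leaves this is a standard consequence of Milliken's theorem~\cite{milliken}; see Bodirsky~\cite{bodirsky}. The version above follows by giving a tuple of leaves $(p_1,q_1,\dots,p_k,q_k)$ the colour of $(p_1\wedge q_1,\dots,p_k\wedge q_k)$. Indeed, two tuples of nodes of the same shape arise from tuples of leaves of the same shape, as one sees by adding a leaf on each unoccupied side of each internal node in their closures.

In both of the proofs below, only finitely many transductions are used. It therefore suffices to produce tree orders of unbounded height.

\begin{proposition}
\label{prop-disjoint-nests}
If the members of $\C$ contain $(\sqcup,r)$-nests of every height, or $(\boxtimes,r)$-nests of every height, then $\C$ transduces all tree orders.
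\end{proposition}
\begin{proof}
An \emph{$s$-system of height $h$} consists of boxes $V_x$ and vertices $z_x\in V_x$, for $x\in T_h$, such that
\begin{itemize}
\item $V_y\subseteq V_x$ when $y$ is below $x$,
\item $V_x$ and $V_y$ are separated when $x$ and $y$ are incomparable, and
\item $d_x(z_x,z_\ell)\le s$ for every leaf $\ell$ below $x$, where $d_x$ denotes distance within $V_x$.
\end{itemize}
After complementing if necessary, our nests give $r$-systems of every height. Let $s\ge 1$ be minimal such that the members of $\C$ contain $s$-systems of every height, and consider such a system.

Call $(y,x,\ell)$ a \emph{fork} if $x$ is an internal node, $\ell$ is a leaf, and these two are incomparable and below $y0$. The fork is \emph{short} if $d_y(z_x,z_\ell)\le s$. As $V_x$ and $V_\ell$ are separated, a path witnessing this has an interior vertex; fix one and call it $w(y,x,\ell)$. A node $m$ \emph{disturbs} this short fork if it is below $y0$, is incomparable with both $x$ and $\ell$, and satisfies
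\[
	d_y\bigl(w(y,x,\ell),\,z_m\bigr)\le s-1.
\]
By passing to subtrees we obtain $s$-systems of arbitrarily large height $h$ in which shortness and disturbance depend only on shape. There are three cases.

Suppose first that no fork is short. For an internal node $x$ and a leaf $\ell$, both below $0$, the vertices $z_x$ and $z_\ell$ are then within distance $s$ in the box at the root if and only if $\ell$ is below $x$. Comparing these sets of leaves by inclusion defines a tree order of height $h-2$ on the vertices $z_x$.

Suppose next that there are short forks but none is disturbed. Set $n=2^{h-3}$. Choose $n$ incomparable internal nodes $x_i$ below one of $00$ and $01$, and $n$ leaves $\ell_j$ below the other, in such a way that the forks $(\epsilon,x_i,\ell_j)$ at the root $\epsilon$ have a short shape. In $V_\epsilon$, the vertex $w(\epsilon,x_i,\ell_j)$ is within distance $s-1$ of $z_{x_i}$ and $z_{\ell_j}$, but of no other $z_{x_{i'}}$ or $z_{\ell_{j'}}$. By marking a suitable set of the vertices $w(\epsilon,x_i,\ell_j)$ we can therefore define any relation between two sets of size $n$. In particular, we can define the relation between the nodes of a tree and the leaves below them, and hence a tree order of height $h-4$.

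Finally, suppose that some node $m$ disturbs a short fork $(y,x,\ell)$. Given any node $y'$ of length at most $h-5$, we can reproduce this shape below $y'$ so that the part of $m$ is played by an arbitrary node of the same kind (leaf or internal) below a fixed node $m'$, where $m'$ is at most three levels below $y'$. Thus a single vertex $w_{y'}\in V_{y'}$ is within distance $s-1$, in $V_{y'}$, of $z_p$ for every node $p$ of that kind below $m'$. Starting from the root, build a new tree by taking the two children of $m'$ to be the children of $y'$, and stop at height $\lfloor (h-1)/4\rfloor$. Keep the boxes, assign $w_{y'}$ to each new internal node $y'$, and assign to each new leaf a vertex $z_p$ with $p$ below it and of the required kind. The result is an $(s-1)$-system. By the minimality of $s$, this case occurs for only finitely many $h$.
\end{proof}

\begin{proposition}
\label{prop-ordered-nests}
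If the members of $\C$ contain $(\oslash,r)$-nests of every height, then $\C$ transduces all tree orders.
\end{proposition}
\begin{proof}
For a leaf $m$, denote the row and column of $V_m$ by $a_m$ and $b_m$. For any vertex $w$ we write $w\to m$ or $m\to w$ according to the direction of the arc between $w$ and whichever of $a_m$ and $b_m$ lies on the opposite side to $w$.

For all leaves $\ell<\ell'$, use (N3) to fix a directed path $P(\ell,\ell')$ of length at most $r$ from $a_{\ell'}$ to $a_\ell$ within $V_{\ell\wedge\ell'}$. We pass to a subtree, of arbitrarily large height $h$, in which these paths all have the same length and the following data depend only on the shape of the leaves involved: the arcs between the successive vertices of $P(\ell,\ell')$ and a leaf $m$, and the arcs between those of two paths $P(\ell,\ell')$ and $P(m,m')$.

Let $N$ be the set of nodes of length at most $h-4$ that are concatenations of copies of $0101$ and $0110$. Under the prefix order, $N$ is a tree order of height $\lfloor h/4\rfloor-1$. For $y\in N$, consider the path $P(\ell,\ell')\subseteq V_y$, where $\ell$ and $\ell'$ are the leftmost and rightmost leaves below $y$. The triples $(\ell,\ell',m)$ with $m$ a leaf below $y01$ all have the same shape, and for these we have $m\to a_{\ell'}$ and $a_\ell\to m$. Hence the path has consecutive vertices $u_y$ and $v_y$, in positions which do not depend on $y$, such that
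\[
	m\to u_y\to v_y\to m\quad\text{for every leaf $m$ below $y01$.}
\]

For each $y\in N$ choose a leaf $p_y$ below $y0100$ and a leaf $q_y$ below $y0111$, and let $\Lambda$ be the set of all these (distinct) leaves. The members of $\Lambda$ below $y$ form the interval $[p_y,q_y]$ of $\Lambda$, and they are all below $y01$. The arcs between $V_y$ and the other leaves are dictated by (N2). Thus for $m\in\Lambda$,
\[
	m\to u_y\iff m\le q_y
	\qquad\text{and}\qquad
	v_y\to m\iff m\ge p_y.
\]
The pairs $\{a_m,b_m\}$ for $m\in\Lambda$ and their order are definable once these vertices are marked, because $a_m$ is adjacent to $b_{m'}$ precisely when $m\le m'$. So a formula can recover $q_y$ from $u_y$ and $p_y$ from $v_y$. In particular, the $u_y$ are distinct, as are the $v_y$.

Call $u_x$ and $v_y$ \emph{partners} if $u_x\to v_y$ and $p_y\le q_x$. This relation is definable, and it holds when $x=y$. It fails when $x$ and $y$ are incomparable, since $q_x<p_y$ if $x$ is to the left of $y$, while $v_y\to u_x$ if $x$ is to the right of $y$. By our choice of subtree, it holds either always or never when $y$ is strictly below $x$, and either always or never when $x$ is strictly below $y$.

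If it never holds when $x$ is strictly below $y$, then $v_x$ is the partner $v_y$ of $u_x$ for which $p_y$ is least. If it never holds when $y$ is strictly below $x$, then $u_y$ is the partner $u_x$ of $v_y$ for which $q_x$ is greatest. In both cases we recover the intervals $[p_y,q_y]$, and their inclusion order is the tree order on $N$. In the remaining case, $u_x$ and $v_y$ are partners exactly when $x$ and $y$ are comparable, and then $x'$ is below $x$ if and only if every partner of $u_{x'}$ is a partner of $u_x$.
\end{proof}

As every class transduces its hereditary closure, Propositions~\ref{prop-nests}, \ref{prop-disjoint-nests}, and \ref{prop-ordered-nests} combine to give our structural result.

\begin{theorem}
\label{thm-depth}
A class of bipartite graphs of unbounded staircase depth transduces either all tree orders or a class containing a subdivision of every subcubic graph.
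\end{theorem}

\section{The Ladder Encoding}
\label{sec-ladders}

We next encode graphs of bounded depth by boundedly many simple relations, which take the place of the domino words of~\cite{abrv}. It is essential that these relations be definable in the graph. The main difficulty lies with disjoint sums, since first-order logic cannot tell whether two vertices belong to the same component.

A \emph{ladder} is a relation between rows and columns such that, within each of its connected components, the neighbourhoods of the rows are nested. Every product of a set of rows and a set of columns is a ladder. So is the restriction of a ladder to a box, and so is any union of ladders on disjoint boxes.

Call a class of bipartite graphs \emph{legible} if there is an integer $k$ such that, in each of its members, we can mark $k$ sets so that the edge relation is a Boolean combination of $k$ ladders, each defined by a formula of quantifier rank at most $k$. Up to logical equivalence there are only finitely many choices for the formulas and the Boolean combination. We call such a choice a \emph{recipe}.

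We need two standard consequences of Gaifman's locality theorem~\cite{gaifman}. For every $k$ there is an integer $\rho\ge 1$ such that the following hold in every graph with $k$ marked sets, for all formulas $\varphi(u,v)$ of quantifier rank at most $k$.
\begin{enumerate}[label=\textup{(G\arabic*)}, leftmargin=*]
\item The vertices can be coloured, using a number of colours depending only on $k$, so that when $u$ and $v$ are at distance greater than $\rho$, the truth of $\varphi(u,v)$ depends only on their colours.
\item In this graph, $\varphi(u,v)$ is equivalent to a formula whose quantifiers range only over the vertices within distance $\rho$ of $u$ or $v$, taken from a finite list depending only on $k$.
\end{enumerate}

\begin{proposition}
\label{prop-legible-sums}
If $\D$ is hereditary and legible, then the class of all sums of members of $\D$ is legible.
\end{proposition}
\begin{proof}
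Complementation preserves legibility, so we need only consider ordered and disjoint sums.

Given an ordered sum, collect its terms into \emph{groups} from left to right, ending a group as soon as it contains both a row and a column. Only the final group can fail to contain both. Let $g(v)$ be the index of the group containing $v$, and mark each vertex with the residue of $g(v)$ modulo $3$. For vertices $u$ and $v$ on opposite sides with different residues, we have $g(u)<g(v)$ if and only if $u\to v$. If instead both have residue $i$, then $g(u)<g(v)$ if and only if there is a path $u\to v'\to u'\to v$ in which $v'$ and $u'$ have residues $i+1$ and $i+2$. Therefore the relations $g(a)<g(b)$ and $g(a)=g(b)$ between rows $a$ and columns $b$ are definable. Both are ladders, and the first gives the edges between different groups.

Now mark the last term of each group. The unmarked vertices of a group all lie on one side, and within the group all of their arcs lead away from them. So it remains only to describe the edges inside the marked terms. Each marked term containing both a row and a column is definable from any one of its vertices, and we can mark its vertices with its recipe and relativise the formulas of this recipe to it. For each recipe and each $i$, the union of the $i$th ladders of the marked terms using that recipe is then a definable ladder. These ladders, the two above, and products of marked sets together determine the edge relation.

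We turn to disjoint sums, whose terms may be assumed to be connected because $\D$ is hereditary. Colour a term $Z$ as in (G1), and call a pair of its vertices \emph{distant} if their distance exceeds $\rho$. Call a relation \emph{local} if all of its pairs are at distance at most $5\rho$. Let $A$ be the set of rows of $Z$ of one colour and $B$ the set of columns of $Z$ of one colour. We claim that the set of edges in $A\times B$ is a Boolean combination of boundedly many local ladders, definable in $Z$ with bounded quantifier rank, and is contained in their union.

If $A\times B$ contains no distant pair, we take $A\times B$ itself and its intersections with the given ladders of $Z$. Otherwise, for each given ladder $L$, let $M$ be whichever of $(A\times B)\cap L$ and $(A\times B)\setminus L$ contains no distant pair. A pair of $A\times B$ lying in none of these relations $M$ belongs to the same ladders as a distant pair does, and so is not an edge. In the first case $M$ is already a local ladder.

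In the second case, $M$ has no induced path on seven vertices, because the complement of such a path is another such path, and no ladder contains one. The components of $M$ therefore have diameter at most $5$. Let $M^\ast$ consist of all pairs of a row and a column lying in the same component of $M$. Then $M^\ast$ and $M^\ast\cap L$ are definable local ladders whose difference is $M$, proving the claim.

By (G2), applied to the new formulas and marks, each of these local ladders is defined in $Z$ by one of finitely many formulas that inspect only a bounded neighbourhood of their arguments. Such a formula has the same meaning in the whole sum as in $Z$. We may thus once again mark each term with its recipe and take unions of corresponding ladders, adding to each formula the requirement that its arguments be within distance $5\rho$. A pair is an edge if and only if it lies in at least one of these unions and satisfies the Boolean combination prescribed by its marks.
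\end{proof}

If a graph is split into four boxes from a legible class, then we can mark these boxes and relativise their formulas. Induction on depth therefore yields the following.

\begin{proposition}
\label{prop-legible}
Every class of bipartite graphs of bounded staircase depth is legible.
\end{proposition}

\section{Skeletons and Panels}
\label{sec-skeletons}

We now return to arbitrary graphs. Given a graph $G$, let $G^\times$ be the bipartite graph which has a row and a column for each vertex of $G$, with the row $u$ adjacent to the column $v$ when $uv$ is an edge of $G$. Every class $\C$ transduces the class $\C^\times=\{G^\times : G\in\C\}$.

Suppose that $\C^\times$ has bounded depth. For $G\in\C$, let $L_1,\dots,L_k$ be the ladders on $G^\times$ provided by Proposition~\ref{prop-legible}. In each component of $L_i$ that contains an edge, group together the rows with equal $L_i$-neighbourhoods, and likewise the columns. The resulting classes can be listed as
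\[
	A_1,\ B_1,\ A_2,\ B_2,\ \dots,\ A_m,\ B_m
\]
so that a row in $A_p$ is related to a column in $B_q$ if and only if $p\le q$. The \emph{skeleton} of $G$ consists of the vertices of $G$ (without its edges) together with, for every such list, a path of $2m$ new \emph{links} representing its classes in order. Each link is also joined to the vertices of $G$ in its class.

\begin{proposition}
\label{prop-skeleton}
Suppose that $\C^\times$ has bounded depth, and let $\mathcal{S}$ be the class of skeletons of members of $\C$. Then $\C$ can be obtained from $\mathcal{S}$ by a monadic second-order transduction, and $\C$ transduces the class of all subgraphs of members of $\mathcal{S}$.
\end{proposition}
\begin{proof}
For the first statement, mark the vertices of $G$ with its recipe, and mark each link with the index of its ladder, its side, and its position in its path modulo $3$. The last of these marks directs the paths. The pair $(u,v)$ lies in $L_i$ if and only if the row link of $u$ for $L_i$ precedes the column link of $v$ for $L_i$ on a path. This can be expressed in monadic second-order logic, and the ladders determine $G$.

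For the second, mark one representative of each class and use $2k$ further copies of $G$ to hold the links. Equality and inclusion of $L_i$-neighbourhoods are first-order definable, and hence so are the lists above and their successor relations. Thus the edges of the skeleton are given by $2k+1$ definable partial functions: one sends each link to its successor, and the others send each vertex to its links. Any set of edges can now be specified by marking a subset of the domain of each function.
\end{proof}

A path decomposition of the skeleton is our counterpart of the panel encoding, and the main theorems follow by asking whether one of bounded width exists.

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
A monadic second-order transduction can undo subdivisions. So by (W2) and (W3), a class which transduces a subdivision of every binary tree has unbounded linear clique-width.

Conversely, suppose that $\C$ transduces no class containing a subdivision of every binary tree. Then neither outcome of Theorem~\ref{thm-depth} is possible for $\C^\times$, which therefore has bounded depth. By (W1) and the second part of Proposition~\ref{prop-skeleton}, the skeletons have bounded path-width. By (W2) and the first part, $\C$ has bounded linear clique-width.
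\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-walls}]
Suppose that $\C$ transduces no class containing a subdivision of every wall. Ne\v{s}et\v{r}il, Ossona de Mendez, Pilipczuk, Rabinovich, and Siebertz~\cite{noprs} proved that a class which excludes a half-graph and does not transduce all graphs cannot transduce all finite linear orders. So under either hypothesis, $\C$ does not transduce all tree orders. Since walls are subcubic, Theorem~\ref{thm-depth} shows that $\C^\times$ has bounded depth. As in the previous proof, the skeletons then have bounded tree-width, and thus $\C$ has bounded clique-width, a contradiction.
\end{proof}

Some authors do not allow transductions to copy their input. This makes no difference to our conclusions.

\begin{observation}
The subdivisions in Theorems~\ref{thm-linear} and \ref{thm-walls} can be produced without copying.
\end{observation}
\begin{proof}
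Suppose that our transduction uses $k$ copies, and let $H$ be a binary tree with an edge, or a wall, as appropriate. Sets of edges of a subcubic graph can be specified by boundedly many marks. By starting from a larger tree or wall and taking a subgraph, we can therefore produce a subdivision of $H$ in which every edge is subdivided at least $3k$ times. Partition this graph into connected pieces of between $k$ and $3k+1$ vertices whose contraction leaves a subdivision of $H$. Any $j$ pieces contain copies of at least $j$ input vertices, so by Hall's theorem the pieces can be represented by copies of distinct input vertices. The contracted graph is definable on these representatives, and hence on the input vertices themselves once they are marked with the copy intended.
\end{proof}

\section{Conclusion}

Every tree is a contraction of a binary tree, and monadic second-order transductions can perform such contractions. Theorem~\ref{thm-linear} therefore shows that modular counting can be omitted from the theorem of Boja\'nczyk and Ohlmann~\cite{bo}.

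\begin{corollary}
A class of graphs has unbounded linear clique-width if and only if all trees can be obtained from it by a monadic second-order transduction.
\end{corollary}

Decidability of the monadic second-order theory passes from a class to its image under a transduction, and then to the planar members of this image. Seese~\cite{seese} proved that a class of planar graphs with a decidable monadic second-order theory has bounded tree-width. Thus Theorem~\ref{thm-walls} has the following consequence.

\begin{corollary}
Seese's conjecture holds for every class that excludes a half-graph, and for every class that does not transduce all tree orders.
\end{corollary}

We have not proved Seese's conjecture, or the conjecture on walls, for the classes that do transduce all tree orders. Our argument stops as soon as it meets a tree order, which is an obstruction to bounded linear clique-width but not to bounded clique-width. To go further along these lines, one would need to supplement the three sums by an operation indexed by trees, and to prove analogues of Propositions~\ref{prop-tight} and \ref{prop-legible-sums} for it. The latter seems the more serious task, because our proof uses the fact that residues modulo $3$ suffice to recover the groups of an ordered sum, and we know of no comparable marking for trees.

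\end{document}
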